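# A proof of the Vol-Det Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\operatorname{vol}(S^3\setminus L)<2\pi\log\det(L)$ for every hyperbolic alternating link $L$. This is the Vol-Det Conjecture of Champanerkar, Kofman and Purcell, and the constant $2\pi$ is optimal. We also prove its toroidal version, which bounds volume by a two-variable Mahler measure. The proof combines a new lower bound for the number of perfect matchings of a planar bipartite graph with a new upper bound for the volume of a 3-manifold in terms of a Heegaard diagram.

## 1. Introduction

Champanerkar and Kofman [CK05] asked whether a natural measure of the size of the Jones polynomial $V_L$ is related to the hyperbolic volume of $S^3\setminus L$. If $L$ has a connected alternating diagram with Tait graph $G$, then
$$\det(L)=|V_L(-1)|=\max_{|t|=1}|V_L(t)|=\tau(G),$$
where $\tau$ counts spanning trees. Dunfield observed experimentally that $\log\det(L)$ is nearly linear in the volume. The *Vol-Det Conjecture* [CKP16, Conjecture 1.10] states that $\operatorname{vol}(S^3\setminus L)<2\pi\log\det(L)$ for every hyperbolic alternating link. No constant smaller than $2\pi$ works [CKP16, Corollary 1.11].

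**Previous results.** The best general bound was Stoimenow's $\operatorname{vol}\le 28.64\log(\det/2)$ [St], which rests on the twist-number bound of Lackenby, Agol and D. Thurston. Egorov and Vesnin [EV] improved the additive constant for diagrams with more than eight twist regions. The conjecture itself was known for:

- knots with at most 16 crossings [CKP16];
- 2-bridge links and alternating 3-braids [Bu];
- links whose crossing number is exponentially large in the twist number [Bu, EV];
- further infinite families, including ones approximating certain lattices [CKL, CK25].

Much of this work uses Adams's bipyramid volume, which can exceed the conjectured bound on lattices [CK25].

**New results.**

**Theorem A.** *Let $L\subset S^3$ be a hyperbolic link and $G$ the Tait graph of any diagram of $L$. Then $\operatorname{vol}(S^3\setminus L)<2\pi\log\tau(G)$. In particular, if $L$ is alternating,*
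$$\operatorname{vol}(S^3\setminus L)<2\pi\log\det(L).$$

The *overlaid graph* of a diagram is the bipartite graph with a vertex for each region, a vertex for each crossing, and an edge for each corner.

**Theorem B.** *Let $L\subset T^2\times I$ be a hyperbolic link with a diagram whose regions are discs. Assume that the lifts to $\mathbb R^2$ of its two Tait graphs have no loops or cut vertices. Let $P_B(z,w)$ be the dimer characteristic polynomial of the overlaid graph $B$, and let $\mathrm m$ denote logarithmic Mahler measure. Then*
$$\operatorname{vol}((T^2\times I)\setminus L)\le 2\pi\,\mathrm m(P_B).$$

For reduced prime alternating diagrams this is the Toroidal Vol-Det Conjecture [CKP19, Conjecture 6.6]. Equivalently, it is the lower bound for spanning tree entropy in [CK25, Conjecture 1]. Equality holds for the square, triangular and hexagonal lattices [CK25].

Both theorems follow from two general inequalities. Graphs may have multiple edges. For a finite bipartite graph $B$, let $\operatorname{pm}(B)$ be the number of perfect matchings. Let $\mathcal P(B)$ be the polytope of edge weights $p_e\ge0$ that sum to $1$ at every vertex. Put
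$$\Lambda(\theta)=-\int_0^\theta\log|2\sin u|\,du,\qquad F(p)=2\sum_e\Lambda(\pi p_e),$$
and $H(x)=-x\log x-(1-x)\log(1-x)$.

**Theorem C.** *If $B$ is planar, $p\in\mathcal P(B)$ and $e_0$ is any edge, then*
$$\log\operatorname{pm}(B)\ge \frac{F(p)}{2\pi}+H(p_{e_0}).$$

A *Heegaard diagram* consists of a closed connected oriented surface $\Sigma$ and two transverse systems $\alpha,\beta$, each of disjoint simple closed curves. It presents the manifold $M$ obtained from $\Sigma\times[-1,1]$ by attaching 2-handles along $\alpha\times\{1\}$ and $\beta\times\{-1\}$. Its *intersection graph* has a vertex for each curve and an edge for each intersection point. Call a graph *elementary* if it is connected and every edge lies in a perfect matching. Write $\operatorname{vol}(M)$ for the total volume of the hyperbolic pieces of $M$.

**Theorem D.** *Suppose $M$ is irreducible and $\partial M$ consists of incompressible tori. If $M$ has a Heegaard diagram whose intersection graph $B$ is elementary with $\operatorname{pm}(B)\ge3$, then*
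$$\operatorname{vol}(M)\le\max_{p\in\mathcal P(B)}F(p).$$

The one deep input is the following.

**Perelman's inequality** (see [AST, Theorem 3.1]). *If a metric $g$ on a closed orientable 3-manifold $Y$ has scalar curvature $R\ge-6$, then $\operatorname{Vol}(g)\ge\operatorname{vol}(Y)$.*

**Method and sources.** The quantity $F/2\pi$ is the entropy in Kenyon's isoradial dimer model [Ke]. Yokota's formula for the Kashaev invariant [Yo] suggests that $F$ should bound volume. Theorem C is a planar analogue of the Schrijver–Gurvits permanent inequality [Gu]. We prove it by evaluating the Murakami–Ohtsuki–Yamada state sum [MOY] at level one.

For Theorem D we build an incomplete hyperbolic manifold of volume $F(p)$ inside $M$. Its singularities can have curvature of either sign, so Perelman's inequality does not apply directly. We remove them using metrics of the form $df^2+\lambda^2k$. Such graph metrics appear in Schoen and Yau's work on Jang's equation, and applying Gauss–Bonnet on level sets goes back to Geroch. Rudd [Ru] recently used Perelman's inequality to bound the volumes of mapping tori from above.

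## 2. Proof of Theorem C

Fix $N\ge2$ and put
$$q=e^{\sqrt{-1}\,\pi/(N+1)},\qquad [k]=\frac{q^k-q^{-k}}{q-q^{-1}},\qquad \rho_i=q^{N+1-2i}.$$
Then $[k]=[N+1-k]$, and $\sum_{i=1}^N\rho_i^{\pm1}=[N]=1$.

A *web* is an $N$-regular bipartite graph $\Gamma$ in the plane, with edges directed from black to white. A *colouring* is a partition of its edges into perfect matchings $M_1,\dots,M_N$. For $i<j$, orient the cycles of $M_i\cup M_j$ along $M_i$. Let $r_{ij}=r_{ji}$ be the number of counterclockwise cycles minus the number of clockwise ones. Give the colouring the weight $q^{\sum_{i<j}r_{ij}}$, and let $W(\Gamma)$ be the sum of all weights.

**Lemma 2.1.** *Exchanging the colours $i,i+1$ along one cycle of $M_i\cup M_{i+1}$ multiplies the weight by $q^{-2}$ if that cycle was counterclockwise, and by $q^2$ otherwise.*

*Proof.* The cycle is reversed, so $r_{i,i+1}$ changes by $\mp2$. Each $2\pi r_{ab}$ is a sum of turning angles along edges and at vertices. For $j\notin\{i,i+1\}$, the colours $i,i+1$ lie on the same side of $j$. Hence $r_{ij}+r_{i+1,j}$ depends only on $M_j$ and $M_i\cup M_{i+1}$, which do not change. ∎

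**Lemma 2.2.** *$W(\Gamma)$ does not depend on which face contains $\infty$.*

*Proof.* Suppose $\infty$ lies immediately to the right of an edge $e$. By Lemma 2.1, the colourings in which $e$ has colour $i$ have total weight $C\rho_i$, with $C$ independent of $i$. In each of them, the cycles through $e$ contribute the factor $\rho_i$. Moving $\infty$ across $e$ reverses exactly those cycles. So $C\sum\rho_i$ becomes $C\sum\rho_i^{-1}$, which is the same number. ∎

Suppose distinct edges $e=bw$ and $e'=b'w'$ have the same face on their right. A *saddle move* across that face replaces them by $bw'$ and $b'w$, giving a web $\Gamma'$.

**Lemma 2.3.** $W(\Gamma')=W(\Gamma)$.

*Proof.* Put $\infty$ at the centre of the saddle. It lies to the right of both old edges and to the left of both new ones. Let $W_{ab}$ be the total weight of the colourings of $\Gamma$ that give $e,e'$ the colours $a,b$. Define $W'_{ab}$ likewise for the new edges of $\Gamma'$.

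If $e,e'$ lie on a common two-coloured cycle, they have the same colour, because $\infty$ lies on one side of that cycle. So when their colours differ we can exchange colours on cycles through $e$ and $e'$ independently. Lemma 2.1 then gives a constant $C$ with $W_{ab}=C\rho_a\rho_b$ for $a\ne b$.

Fix a colour $j$ and a neighbouring colour $j'=j\pm1$. Consider the part of $W_{jj}$ in which $e,e'$ lie on distinct $(j,j')$-cycles. Exchanging colours on the cycle through $e'$ shows that this part equals $C\rho_j^2$. The same statements hold for $\Gamma'$, with a constant $C'$ and with $\rho^{-1}$ in place of $\rho$.

The colourings counted by $W_{jj}$ and by $W'_{jj}$ correspond bijectively. For $l>j$, the saddle turns two counterclockwise $(j,l)$-cycles into one clockwise cycle, or one into two. So $r_{jl}$ drops by $3$. For $l<j$ it rises by $3$. The weight is therefore multiplied by $\rho_j^{-3}$. Moreover, the two edges lie on distinct $(j,j')$-cycles in exactly one of $\Gamma,\Gamma'$. Hence
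$$W_{jj}=C\rho_j^2+C'\rho_j,\qquad W'_{jj}=C\rho_j^{-1}+C'\rho_j^{-2}.$$
Summing, $W(\Gamma)=C[N]^2+C'[N]$ and $W(\Gamma')=C[N]+C'[N]^2$. These agree because $[N]=1$. ∎

**Lemma 2.4.** *A web with $n$ black vertices has $W(\Gamma)=([N]!)^n$.*

*Proof.* For $n=1$ we have $W=\sum_{\sigma\in S_N}q^{\binom N2-2\operatorname{inv}(\sigma)}=[N]!$. Since $W$ is multiplicative over components, by induction we may assume $\Gamma$ is connected and $n>1$.

Take a maximal bundle of edges from $b$ to $w$ in which consecutive edges bound bigons. It has fewer than $N$ edges, so the face to its left is not a bigon. The edges just before and after the bundle on that face are distinct and have the face on their right. The saddle move on them enlarges the bundle. Repeat until the web disconnects. ∎

*Proof of Theorem C.* By continuity we may assume $p$ is rational. Choose $N$ so that all $m_e=Np_e$ are integers. Replace each edge $e$ by $m_e$ parallel copies. This gives a web $\Gamma$ with $n$ black vertices, where $\sum m_e=nN$.

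Put $\infty$ to the right of the copies of $e_0$. Let $W_J$ be the total weight of the colourings that use the colour set $J$ on those copies. By Lemma 2.1, $W_J=C\prod_{i\in J}\rho_i$. The $q$-binomial theorem gives
$$\sum_{|J|=m_{e_0}}\ \prod_{i\in J}\rho_i=\frac{[N]!}{[m_{e_0}]!\,[N-m_{e_0}]!}=1 .$$
So $|W_J|=([N]!)^n$ for every $J$.

A colouring of $\Gamma$ projects to an $N$-tuple of perfect matchings of $B$. Permuting colours among the copies of an edge changes only the orientations of the bigons formed by those copies. So the colourings over a given tuple have total weight of modulus $\prod_e[m_e]!$. Apply the triangle inequality for each $J$:
$$\operatorname{pm}(B)^N\ \ge\ \binom N{m_{e_0}}\frac{([N]!)^n}{\prod_e[m_e]!}\ =\ \binom N{m_{e_0}}\frac{(N+1)^n}{\prod_e\prod_{k=1}^{m_e}2\sin\frac{k\pi}{N+1}}.$$
Take logarithms, divide by $N$, and let $N\to\infty$. ∎

## 3. Scalar curvature

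In this section $Y$ is a closed oriented 3-manifold, $k$ is a Riemannian metric, and $f$ is a circle-valued Morse function with level surfaces $\Sigma_t$. For a smooth function $\lambda>0$ put
$$g_\lambda=df^2+\lambda^2k .$$
Away from critical points, the gradient flow of $f$ gives coordinates in which
$$k=m^2dt^2+h_t,\qquad g_\lambda=n^2dt^2+\lambda^2h_t,\qquad n=\sqrt{1+\lambda^2m^2}.$$
The symbols $K,\nabla,\Delta,dA$ denote the Gauss curvature, gradient, Laplacian and area form of $h_t$. A dot denotes $\partial_t$, and $P=\frac12h^{-1}\dot h$. We write $\sigma_2$ for the second elementary symmetric function of the eigenvalues of an operator.

### 3.1. Almost constant scalar curvature

**Proposition 3.1.** *Suppose no component of a regular level of $f$ is a sphere. Then for every $\varepsilon>0$ there is a $\lambda$ with $R(g_\lambda)>-6$ and $\int(R(g_\lambda)+6)\,dV_\lambda<\varepsilon$.*

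*Proof.* Write $\lambda=e^\phi$, $\hat k=e^{2\phi}k$, $W=(1+|df|_{\hat k}^2)^{1/2}$ and $w=W^{-1}\operatorname{grad}_{\hat k}f$. Locally $g_\lambda$ is the induced metric on the graph of $f$ in $(Y,\hat k)\times\mathbb R$. The Gauss equation gives
$$R(g_\lambda)=R(\hat k)-2\operatorname{Ric}_{\hat k}(w,w)+2W^{-2}\sigma_2(g_\lambda^{-1}\operatorname{Hess}_{\hat k}f).\tag{1}$$
Its principal part in $\phi$ is $-(4-2|w|^2)\Delta_{\hat k}\phi+2\operatorname{Hess}\phi(w,w)$. This is elliptic because $|w|_{\hat k}<1$. So
$$\mathcal F(\phi)=(R(g_\lambda)+6)\,dV_\lambda/dV_k$$
is an elliptic operator of the form $-a^{ij}(x,\phi)\phi_{ij}+b(x,\phi,d\phi)$, with $b$ a polynomial of degree at most two in $d\phi$.

*Lower barrier.* Fix a smooth $\phi_1$, put $\phi=\phi_1-\ell$, and let the constant $\ell\to\infty$. By (1), $|\mathcal F(\phi)|\le C(e^\phi W+(e^\phi W)^{-1})$. Since $e^\phi W=(e^{2\phi}+|df|_k^2)^{1/2}$, this is at most $C'/|df|_k$, which is integrable. Near a regular point, $n=1+O(e^{-2\ell})$ in $C^2$, so $R=2e^{-2\phi}(K-\Delta\phi_1)+O(1)$. Dominated convergence gives
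$$\int\mathcal F(\phi_1-\ell)_+\,dV_k\longrightarrow2\iint(K-\Delta\phi_1)_+\,dA\,dt .$$

On each component of each regular level, the mean $\bar K$ of $K$ is nonpositive. Solve $\Delta\psi=K-\bar K$ there, with $\psi$ of mean zero. Take $\phi_1=\zeta(f)\psi$, where $0\le\zeta\le1$ vanishes near the critical values. Then $(K-\Delta\phi_1)_+\le(1-\zeta)|K|$. Since $\iint|K|\,dA\,dt<\infty$, the limit above can be made arbitrarily small. We obtain a function $\phi_-$ and a smooth function $\omega>\max(0,\mathcal F(\phi_-))$ with $\int\omega\,dV_k<\varepsilon$.

*Upper barrier.* For constant $\phi\to+\infty$, (1) gives $R\to0$ uniformly. So $\mathcal F(\phi_+)>\omega$ for a large constant $\phi_+>\phi_-$.

*Solution.* Substitute $\phi=\phi_-+\frac12(1+u)(\phi_+-\phi_-)$. Then $\mathcal F(\phi)=\omega$ becomes an equation $\mathcal G(u)=0$ of the same form, with $\mathcal G(-1)<0<\mathcal G(1)$. Consider
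$$\theta\,\mathcal G(u)+(1-\theta)(u-\Delta_ku)=0,\qquad0\le\theta\le1 .$$
Evaluating at an extremum shows that no solution has $\max|u|=1$. For $|u|\le1$ these equations are uniformly elliptic with quadratic growth in $du$, and can be written in divergence form. Bounded solutions of such equations satisfy uniform $C^{1,\alpha}$ bounds [LU, Chapter 4]. The Leray–Schauder degree on $\{|u|<1\}$ is therefore independent of $\theta$, and it is $1$ at $\theta=0$. So $\mathcal F(\phi)=\omega$ has a solution, which is smooth by elliptic regularity. ∎

### 3.2. The action

Define
$$I(\lambda)=\operatorname{Vol}(g_\lambda)-\tfrac14\int(R+6)\,dV_\lambda=-\tfrac14\int(R+2)\,dV_\lambda .$$
For any metric, let $\nu$ and $A$ be the unit normal and shape operator of the levels, and put $Z=(\operatorname{tr}A)\nu-D_\nu\nu$. The Ricci identity and the Gauss equation give
$$\operatorname{div}Z=2\det A-\operatorname{Ric}(\nu,\nu),\qquad R=2K_{\rm level}+2\det A-2\operatorname{div}Z.\tag{2}$$
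At distance $r$ from a critical point, $Z=O(1/r)$ and the terms of (2) are $O(1/r^2)$. So $\operatorname{div}Z$ integrates to zero.

For $g_\lambda$ we have $K_{\rm level}=\lambda^{-2}(K-\Delta\log\lambda)$, $A=(P+\dot\lambda/\lambda)/n$ and $dV_\lambda=n\lambda^2dA\,dt$. Integration by parts on the levels and Gauss–Bonnet give
$$I(\lambda)=-\pi\int\chi(\Sigma_t)\,dt-\frac12\iint Q\,dA\,dt,\tag{3}$$
$$Q=(n-1)K+\frac{\nabla n\cdot\nabla\lambda}{\lambda}+n\lambda^2+\frac{\det(\lambda P+\dot\lambda)}n .$$
We will use
$$\frac{\nabla n\cdot\nabla\lambda}\lambda=\frac{m^2|\nabla\lambda|^2+\lambda m\,\nabla m\cdot\nabla\lambda}{n}.\tag{4}$$

We need two pointwise lower bounds for $Q$, each valid for all $\lambda$. For a symmetric $2\times2$ operator, let $\operatorname{sh}$ denote half the difference of its eigenvalues, taken nonnegative.

**Lemma 3.2.** *Where $\operatorname{sh}(P)^2+\frac14|\nabla m|^2\le1+\varepsilon$ and $m^2|K|\le\varepsilon$, we have $Q\ge-2\varepsilon n\lambda^2$.*

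*Proof.* We have $0\le n-1\le\frac12\lambda^2m^2$ and $\det(\lambda P+\dot\lambda)\ge-\lambda^2\operatorname{sh}(P)^2$. Also (4) is at least $-\lambda^2|\nabla m|^2/4n$. So $Q\ge\lambda^2(n-\frac{1+\varepsilon}n-\frac\varepsilon2)$, and $n\ge1$. ∎

Now work on an open set where $g_1=df^2+k$ is hyperbolic. Using $g_1$, put
$$s=|df|,\qquad c=\sqrt{1-s^2},\qquad S=\operatorname{Hess}f .$$
Split $S$ into its normal, mixed and tangential parts $S_{00},S_{0\perp},S_\perp$. Let $\hat S$ be the matrix of $S$ in a $k$-orthonormal frame. Its parts are $S_{00}/c^2$, $S_{0\perp}/c$ and $S_\perp$. Put $E=S_{00}\operatorname{tr}S_\perp-|S_{0\perp}|^2$. Since $A=S_\perp/s$, $\partial_\nu s=S_{00}$ and $\nabla s=S_{0\perp}$, we have
$$m=\frac cs,\quad P=\frac{S_\perp}{s^2},\quad|\nabla m|=\frac{|\hat S_{0\perp}|}{s^2},\quad K=\det A-1,\quad dA\,dt=s\,dV_1,\tag{5}$$
$$Z=(\operatorname{tr}A)\nu-\nabla\log s,\quad Z(c^2)=-2E,\quad\sigma_2(\hat S)=s^2\det A+E/c^2.\tag{6}$$

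**Lemma 3.3.** *Put $\mu=sn=\sqrt{s^2+c^2\lambda^2}$ and $\Phi=1+\frac{\mu-1}{c^2}=\frac{\lambda^2+\mu}{1+\mu}$. Where $g_1$ is hyperbolic and $\sigma_2(\hat S)\le0$,*
$$sQ\ \ge\ -2-sK+\operatorname{div}(\Phi Z).$$
*Here $Z$ and the divergence refer to $g_1$.*

*Proof.* Let $d=\det A$. By (4), (5) and (6),
$$s(Q+K)=\frac{c^2|\nabla\lambda|^2+(\partial_\nu\lambda)^2}\mu+\frac\lambda\mu Z(\lambda)+\mu(d-1)+\mu\lambda^2+\frac{\lambda^2d}\mu .$$
As a function of $\lambda$ and $c^2$, $\Phi$ has partial derivatives $\lambda/\mu$ and $-(\mu-1)^2/(2\mu c^4)$. By (2) and (6),
$$\operatorname{div}(\Phi Z)=\frac\lambda\mu Z(\lambda)+\frac{(\mu-1)^2}{\mu c^4}E+2\Phi(d+1).$$
Substituting $\lambda^2=1+(\mu^2-1)/c^2$ gives
$$\mu+\frac{\lambda^2}\mu-2\Phi=-\frac{s^2(\mu-1)^2}{\mu c^2},\qquad\mu\lambda^2-\mu-2\Phi=-2+\frac{(\mu-1)^2(\mu+2)}{c^2}.$$
Therefore
$$s(Q+K)+2-\operatorname{div}(\Phi Z)=\frac{c^2|\nabla\lambda|^2+(\partial_\nu\lambda)^2}\mu+\frac{(\mu-1)^2}{c^2}\Big(\mu+2-\frac{\sigma_2(\hat S)}\mu\Big),$$
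which is nonnegative. ∎

## 4. A hyperbolic model for a Heegaard diagram

Assume the hypotheses of Theorem D.

### 4.1. Choosing angles

We first arrange that every vertex of $B$ has degree at least three. Since $B$ is elementary and $\operatorname{pm}(B)\ge3$, no vertex has degree one, and a vertex of degree two has distinct neighbours.

Suppose, say, that $\alpha_0$ meets only $\beta_1$ and $\beta_2$, once each. Slide $\beta_1$ over $\beta_2$ along an arc of $\alpha_0$. Slide the other $\alpha$-curves over $\alpha_0$ to remove them from $\beta_2$, and destabilize the pair $(\alpha_0,\beta_2)$. In $B$ this deletes $\alpha_0$ and merges its two neighbours. It preserves $M$ and the hypotheses, and it identifies the old and new polytopes. It preserves $F$, because $\Lambda(\theta)+\Lambda(\pi-\theta)=0$. Repeating, we may assume all degrees are at least three.

Let $\Pi$ be a convex polygon inscribed in the unit circle, whose sides cut off arcs of lengths $2\theta_e$. Milnor's formula for the volume of an ideal cone [Mi] states that
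$$\int_\Pi\frac{dy}{2(1-|y|^2)}=\sum_e\Lambda(\theta_e).\tag{7}$$

**Lemma 4.1.** *A maximizer $p$ of $F$ has $0<p_e<1$ for all $e$. There are numbers $r_z>0$, one for each vertex $z$, with $\sin\pi p_e=r_zr_{z'}$ for every edge $e=zz'$.*

*Proof.* Let $p^*$ be the average of all perfect matchings. Its coordinates lie in $(0,1)$. Applying (7) at each vertex gives $F(p^*)>0$. So $p$ is not a perfect matching.

Call a vertex *frozen* if it meets an edge with $p_e=1$. Let $j_e\in\{0,1,2\}$ be the number of frozen ends of $e$. As $\delta\downarrow0$,
$$F(p+\delta(p^*-p))-F(p)=2\pi\kappa\,\delta\log(1/\delta)+O(\delta),$$
$$\kappa=\sum_{p_e=0}p_e^*-\sum_{p_e=1}(1-p_e^*)=\sum_{p_e=0}p_e^*\Big(1-\frac{j_e}2\Big).$$
Maximality forces $j_e=2$ whenever $p_e=0$. If there were such an edge, the set of frozen vertices would be nonempty and closed under adjacency. Then $p$ would be a perfect matching. So all $p_e$ lie in $(0,1)$. The last assertion is the Lagrange multiplier condition. ∎

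Fix this $p$ and put $\theta_e=\pi p_e$.

### 4.2. Blocks

Give $\mathbb R^4$ the form $\langle x,y\rangle=x_0y_0-x_1y_1-x_2y_2-x_3y_3$, and use the hyperboloid model of $\mathbb H^3$. For a future timelike vector $v$, put $|v|=\langle v,v\rangle^{1/2}$ and $\hat v=v/|v|$. To two such vectors with $\langle v,w\rangle=1$ associate
$$x(v,w)=\text{the midpoint of }\hat v\text{ and }\hat w,\qquad f_0=\tfrac12\log(|w|/|v|).$$

For each curve $z$ of the diagram, let $\Pi_z$ be the inscribed polygon whose sides cut off the arcs $2\theta_e$, in the order of the intersection points along $z$. Remove its vertices. The *block* of $z$ is $(-1,1)\times\Pi_z$. To a point $(u,y)$ of it assign the vectors
$$r_z(1,u,0,0)\qquad\text{and}\qquad r_z^{-1}(1,0,y_1,y_2).$$
Call them $(v,w)$ if $z$ is an $\alpha$-curve, and $(w,v)$ if $z$ is a $\beta$-curve.

Put $a=\sqrt{1-u^2}$, $b=\sqrt{1-|y|^2}$ and $\xi=\hat v+\hat w$. The map $x(v,w)$ pulls the hyperbolic volume back to
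$$\frac{|\det(\xi,\partial_u\xi,\partial_{y_1}\xi,\partial_{y_2}\xi)|}{|\xi|^4}\,du\,dy=\frac{a+b}{4ab^2(1+ab)^2}\,du\,dy.\tag{8}$$
In particular it is an immersion, and gives the block a hyperbolic metric. Substitute $u=\sin\varphi$ and use
$$\int_{-\pi/2}^{\pi/2}\frac{\cos\varphi+b}{(1+b\cos\varphi)^2}\,d\varphi=\Big[\frac{\sin\varphi}{1+b\cos\varphi}\Big]_{-\pi/2}^{\pi/2}=2 .$$
By (7), the block has volume $\sum_{e\ni z}\Lambda(\theta_e)$.

Co-orient all the curves. Let $e$ be an intersection point of an $\alpha$-curve $z$ with a $\beta$-curve $z'$, and write $\theta=\theta_e$. In suitable orthonormal coordinates, $\Pi_z$ lies in $\{y_1\le\cos\theta\}$ and its side $e$ is $(\cos\theta,u'\sin\theta)$, $|u'|<1$. We choose them so that $u'$ increases along the co-orientation of $z'$. Do the same for $\Pi_{z'}$. Glue the two blocks along open squares by
$$\big(u,(\cos\theta,u'\sin\theta)\big)\sim\big(u',(\cos\theta,u\sin\theta)\big).$$
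Doing this for every $e$ produces a manifold $X$ without boundary.

**Lemma 4.2.** *The block metrics form a hyperbolic metric $g_1$ on $X$, of volume $F(p)$. The functions $|v|$ and $|w|$ are well defined on $X$.*

*Proof.* Consider the Lorentz involution
$$x\mapsto\Big(\frac{x_0-x_2\cos\theta}{\sin\theta},\ x_3,\ \frac{x_0\cos\theta-x_2}{\sin\theta},\ x_1\Big).$$
Because $r_zr_{z'}=\sin\theta$, it matches the pairs $(v,w)$ of the two blocks along the square. Apply it to the block of $z'$. Both blocks then consist of pairs
$$v=r_z(1+\eta'\cos\theta,\ u,\ \eta',\ 0),\qquad w=r_z^{-1}(1,\ 0,\ \cos\theta-\eta,\ u'\sin\theta),$$
with $\eta,\eta'\ge0$. On the block of $z$ we have $\eta'=0$, and on the other $\eta=0$. For arbitrary $v,w$ in these two half-planes, $\langle v,w\rangle=1+\eta\eta'\ge1$.

For $x\in\mathbb H^3$, the form $(v,v')_x=2\langle x,v\rangle\langle x,v'\rangle-\langle v,v'\rangle$ is positive definite. If $x=x(v,w)$, the point reflection in $x$ sends $\hat v$ to $\hat w$. So for every $v'$ in the first half-plane,
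$$(v,v')_x=\frac{|v|}{|w|}\langle w,v'\rangle\ \ge\ \frac{|v|}{|w|}=(v,v)_x.\tag{9}$$
Thus $v$ is the unique point of that half-plane with least $x$-norm. Hence $x$ determines $v$, and likewise $w$. The union of the two blocks therefore embeds in $\mathbb H^3$, which gives a chart across the square. Each edge $e$ contributes $\Lambda(\theta_e)$ to two blocks, so the volume is $F(p)$. ∎

### 4.3. The Hessian

**Lemma 4.3.** *The function $f_0$ is $C^1$, and its $c=\sqrt{1-|df_0|^2}$ equals $|v||w|$. It can be approximated in the strong $C^1$ topology by Morse functions $f$ with $|df|<1$ such that:*

1. *$\|\hat S\|<3$ in operator norm;*
2. *$\sigma_2(\hat S)<0$;*
3. *$\operatorname{sh}(S_\perp)^2+\frac14|\hat S_{0\perp}|^2<(1+2c)^2$ wherever $c\le\frac12$.*

*Proof.* Put $\psi_v(x)=\frac12\log(v,v)_x=\log|v|+\frac12\log\cosh(2\operatorname{dist}(x,\hat v))$. Fix a point $x=x(v,w)$ of a block. By (9) and its counterpart for $w$,
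$$-\psi_v\le f_0\le\psi_w$$
on the block. The first is an equality where $v$ is held fixed, and the second where $w$ is held fixed. These two submanifolds have complementary tangent spaces, of dimensions $1$ and $2$ in some order.

It follows that $df_0=d\psi_w=-d\psi_v$ at $x$. This agrees from both sides of a square, so $f_0$ is $C^1$. If $2\delta=\operatorname{dist}(\hat v,\hat w)$, then $s=\tanh2\delta$ and $c=1/\cosh2\delta=|v||w|$.

In an orthonormal frame beginning with $\nu$, both $\psi_v$ and $\psi_w$ have Hessian $\mathcal D=\operatorname{diag}(2c^2,1+c,1+c)$ at $x$. (At a critical point any frame will do.) The forms $\mathcal D\pm S$ are nonnegative and vanish on complementary subspaces. So $\mathcal D^{-1/2}S\mathcal D^{-1/2}$ is, up to sign, an orthogonal reflection. Write $b=1+c$. After rotating the tangential frame, there is $\kappa\in[0,1]$ with
$$\pm\hat S=\begin{pmatrix}2(2\kappa-1)&\sqrt{8b\kappa(1-\kappa)}&0\\ \sqrt{8b\kappa(1-\kappa)}&b(1-2\kappa)&0\\0&0&b\end{pmatrix}.$$
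Hence $\|\hat S\|\le2$, and
$$\sigma_2(\hat S)=-2b+b(2-b)(2\kappa-1)\le-b^2,$$
$$\operatorname{sh}(S_\perp)^2+\tfrac14|\hat S_{0\perp}|^2=b^2\kappa^2+2b\kappa(1-\kappa)\le b^2 .$$
So conditions 1–3 hold for $f_0$ on each block.

At a point of a square, the two one-sided Hessians differ by a form of rank at most one. Conditions 1 and 3 are convex in $S$, and $\sigma_2$ is affine along rank-one segments. So all three hold on the segment joining the two Hessians. They are also open conditions on the 2-jet.

Mollify $f_0$ finely in a locally finite family of charts and patch by a partition of unity. The resulting 2-jets are as close as we like to those of $f_0$ or to these segments, so the conditions persist. A further small perturbation makes the function Morse. ∎

Fix such an $f$, close enough that $|f-f_0|<1$ and that its $c$ is within a factor $2$ of $|v||w|$. By condition 2, $f$ has no local extremum. On a block, $|v||w|=\sqrt{(1-u^2)(1-|y|^2)}$. So every set $\{c\ge\delta\}$ with $\delta>0$ is compact.

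From $c\,dc=-S(\operatorname{grad}f,\cdot)$ and condition 1,
$$|dc|\le3,\qquad|\dot c|\le3c.\tag{10}$$
Hence, for each $T$, the flow lines starting from points with $f=0$ and $c$ sufficiently small exist for $|t|\le T$. They cover $\{|f|\le T\}$ outside a compact set.

### 4.4. Recovering $M$

Let $\Sigma^\circ$ be a regular neighbourhood of $\alpha\cup\beta$ in $\Sigma$, and let $C$ be the closure of its complement. Then $M=M^\circ\cup(C\times[-1,1])$, where $M^\circ$ is $\Sigma^\circ\times[-1,1]$ with the 2-handles attached. Write $X_t=f^{-1}(t)$.

**Lemma 4.4.** *If $f$ is close enough to $f_0$, the ends of each $X_t$ are annuli indexed by the components of $\partial\Sigma^\circ$. Let $T$ be large, and let $U$ be swept out for $|t|\le T$ by flowing small end annuli of $X_0$. Then $\{|f|\le T\}\setminus U$ is homeomorphic to $M^\circ$, and replacing $U$ by $C\times[-T,T]$ gives $M$.*

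*Proof.* For small $\delta$, let $X^\delta=\{|v|\ge\delta,\ |w|\ge\delta\}$. It meets each block in the product of an interval and a polygon with its corners cut off. Regard this product as a 2-handle. These handles are glued along disjoint squares, exactly as their attaching annuli overlap in $\Sigma$. So $X^\delta$ is $M^\circ$ with the annuli $\partial\Sigma^\circ\times[-1,1]$ shrunk to the circles $\{|v|=|w|=\delta\}$. Its top boundary is where $|v|=\delta$, and its bottom boundary is where $|w|=\delta$.

On $\{|v|\le\delta\}$, move $v$ straight towards the nearby null vertex of its segment or polygon, keeping $w$ fixed. This respects the gluings and makes $|v|$ a collar coordinate. The same holds for $w$, and the two motions commute. So $X$ is $X^\delta$ with collars attached, and
$$\{|v|\le\delta,\ |w|\le\delta\}\cong\partial\Sigma^\circ\times(0,\delta]^2 .$$
In the square factor, the levels of $f_0$ are rays from the origin. Take $U=\{|f_0|\le T,\ \max(|v|,|w|)<\delta\}$. Its complement in $\{|f_0|\le T\}$ is $X^\delta$ together with compact collars of the top and bottom. This proves the assertions for $f_0$.

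Sliding along a vector field transverse to the levels of both functions gives a homeomorphism of $X$ that carries $f$ to $f_0$ outside a compact set. Finally, any two choices of $U$ contain a smaller one, from which each differs by annulus bundles over $[-T,T]$. So the choice of $U$ does not matter. ∎

Let $\Sigma_t$ be the closed surface obtained by capping $X_t$ with $C$. For large $|t|$ it is a union of components of $\partial M$, so $\chi(\Sigma_t)=0$.

**Lemma 4.5.** $\displaystyle\int_XsK\,dV_1=2\pi\int_{\mathbb R}\chi(\Sigma_t)\,dt$.

*Proof.* The function $sK=s^{-1}\det S_\perp-s$ is integrable. It suffices to show that $e(t)=\int_{X_t}K\,dA-2\pi\chi(\Sigma_t)$ vanishes for regular $t$.

Let $\Omega$ be the curvature form of the oriented plane bundle $\ker df$, with the connection induced by $g_1$. It is closed and restricts to $K\,dA$ on levels. By condition 1 it is bounded where $c\le\frac12$. Put $U_t=U\cap X_t$. Gauss–Bonnet gives
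$$e(t)=\int_{U_t}\Omega-\int_{\partial(X_t\setminus U_t)}k_g-2\pi\chi(C).$$
By Stokes' theorem, the changes in the two integrals between two levels both equal the flux of $\Omega$ through the frontier of $U$, provided no flux escapes at the ends.

To check this, cut off $\Omega$ between $c=\delta$ and $c=2\delta$. By (10), the error is
$$O\big(\delta^{-1}\operatorname{Vol}\{|f|\le T,\ c\le2\delta\}\big).$$
On this set, the quantities $a,b$ in (8) are comparable and are $O(\sqrt\delta)$. The density (8) is $O(b^{-2})$. For each $y$, the variable $u$ ranges over a set of length $O(b^2)$, and $y$ ranges over corners of total area $O(\delta^2)$. So the error is $O(\delta)$.

Thus $e(t)$ is constant. For large $t$, the curvature $K$ is bounded and $\chi(\Sigma_t)=0$. Also $\int\operatorname{Area}(X_t)\,dt\le\operatorname{Vol}(X)<\infty$. So the constant is zero. ∎

## 5. Proof of Theorem D

Fix a small $\varepsilon>0$. Constants in $O(\varepsilon)$ below are absolute. Choose $c_1\in(0,\varepsilon)$ and a smooth function $\gamma(c)\in[0,1]$ with
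$$\gamma=1\text{ for }c\ge\varepsilon,\qquad\gamma=0\text{ for }c\le c_1,\qquad|c\gamma'(c)|\le\varepsilon .$$
On $X$ put $k=g_1-df^2=m^2dt^2+h_t$. By (5) and Lemma 4.3, on $\{c\le\varepsilon\}$ we have
$$\operatorname{sh}(P)^2+\tfrac14|\nabla m|^2\le1+O(\varepsilon),\qquad m^2|K|=O(\varepsilon).\tag{11}$$

Let $m_0=\varepsilon c_1/4$. Choose $T$ so large that $m<m_0$ on $\{|f|\ge T-1\}$. Then choose $U$ so small that $m<m_0$ on its closure. Form $M$ as in Lemma 4.4, identifying a collar of $\partial C$ with the outer part of the end annuli. Extend $f$ as $t$ and $\gamma$ as $0$. We now extend $k$ to $M$, changing it only where $\gamma=0$ and keeping (11).

**Step 1: extend $h_t$.** Fix a metric $h_*$ on $C$. On the collar put $\varrho_t=dA_{h_t}/dA_{h_*}$, and extend $\varrho_t$ positively over $C\times[-T,T]$. Use the metrics
$$\zeta h_t+(1-\zeta)\varrho_th_*,$$
where the cutoff $\zeta$ is independent of $t$, equals $1$ near $\partial C$, and is supported in the collar. On the collar, both $h=h_t$ and $h=\varrho_th_*$ satisfy
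$$(\operatorname{tr}P-2\operatorname{sh}P)\,h\le\dot h\le(\operatorname{tr}P+2\operatorname{sh}P)\,h,$$
with the original $P$. So does their combination, and therefore $\operatorname{sh}(P)$ does not increase. Beyond the collar it is zero.

**Step 2: flatten near the boundary.** On $T-1\le|t|\le T$, reparametrize the family $h_t$ with speed at most one, so that it is constant near $\pm T$. Its $\operatorname{sh}(P)^2$ is still at most $1+O(\varepsilon)$.

**Step 3: change $m$.** Choose $\eta\in(0,m_0)$ with $\eta^2|K|\le\varepsilon$ on the compact region where $h_t$ was changed. Replace $m$ by $\Gamma(m)$, where $\Gamma$ is smooth and
$$\Gamma=\eta\text{ on }[0,m_0],\qquad\Gamma(m)=m\text{ for }m\ge c_1,\qquad0\le\Gamma'\le1+\varepsilon .$$
Put $m=\eta$ on $C\times[-T,T]$.

Now $k$ is a smooth Riemannian metric on $M$, and a product near $\partial M$. Lemma 3.2 applies where $\gamma<1$, by (11). Lemma 3.3 applies where $\gamma>0$.

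Let $Y$ be the double of $M$. The metric $k$ doubles smoothly. Using $2T-f$ on the second copy extends $f$ to a Morse function $Y\to\mathbb R/4T\mathbb Z$. A sphere in a regular level would bound a ball in the irreducible manifold $M$, and $f$ would have a local extremum in that ball. So there is no such sphere. Let $\lambda$ be given by Proposition 3.1, and put $V=\operatorname{Vol}(g_\lambda)$.

On each copy of $M$, write $Q=\gamma Q+(1-\gamma)Q$, apply the two lemmas, and integrate by parts:
$$-\frac12\iint Q\,dA\,dt\ \le\ \int\gamma\Big(1+\frac{sK}2\Big)dV_1+\frac12\int\Phi\,Z(\gamma)\,dV_1+O(\varepsilon)V .$$
Critical points contribute nothing, since $\Phi Z=O(1/r)$ there.

By (6) and condition 1, $Z(\gamma)=-c\gamma'E/c^2=O(\varepsilon)$. Where $\gamma'\ne0$ we have $\mu\ge s\ge\frac12$. Since $dV_\lambda=\mu\lambda^2dV_1$, it follows that there
$$\Phi\,dV_1\le(1+\lambda^2)\,dV_1\le dV_1+2\,dV_\lambda .$$
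Now insert this in (3), and use Lemma 4.5 to cancel the Euler characteristic term:
$$V-\frac\varepsilon4\ \le\ I(\lambda)\ \le\ 2F(p)+\int_{X\cap\{c\le\varepsilon\}}|sK|\,dV_1+O(\varepsilon)\big(F(p)+V\big).$$
The integral tends to $0$ with $\varepsilon$. So $\limsup_{\varepsilon\to0}V\le2F(p)$. Perelman's inequality gives $V\ge\operatorname{vol}(Y)=2\operatorname{vol}(M)$. Hence $\operatorname{vol}(M)\le F(p)$. ∎

## 6. Links

### Proof of Theorem A

Suppose $G$ is a union of two subgraphs, each with an edge, that meet in one vertex. Then the diagram is a connected sum. A hyperbolic link is prime, so one summand is a diagram of $L$. It has fewer crossings and no more spanning trees.

We may therefore assume that $G$, and hence its dual $G^*$, has no loops or cut vertices. Since $L$ is hyperbolic, $G$ has at least four edges, and so $\tau(G)\ge3$.

Choose two regions adjacent along an arc of the diagram, and call them the roots. Let $B$ be the overlaid graph with the roots deleted. It is planar. By Temperley's bijection [KPW], $\operatorname{pm}(B)=\tau(G)$. Explicitly, direct a spanning tree of $G$ and its dual tree towards the roots, and match each other vertex with its outgoing edge.

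Let $e$ be an edge at a non-root vertex $z$ of $G$. Adding $e$ to a spanning tree of $G-z$ gives a matching that pairs $z$ with $e$. The same holds for $G^*$. Also $B$ is connected, because $G$ minus its root is connected and every edge of $G$ has a non-root end. So $B$ is elementary.

We use the standard Heegaard diagram of a projection, as in [OS]. Let $\mathcal N$ be a regular neighbourhood of the projection graph that contains $L$, and let $\Sigma=\partial\mathcal N$.

- At each crossing, a saddle-shaped disc in $\mathcal N$ separates the two strands. Its boundary is a $\beta$-curve. Cutting along these discs turns $\mathcal N$ into a tubular neighbourhood of $L$.
- Each non-root region gives a disc outside $\mathcal N$. Its boundary is an $\alpha$-curve. Cutting along these discs leaves a solid torus, whose core is a meridian $O$ of the arc between the roots.

This diagram presents the exterior $M$ of $L\cup O$. The curves meet once at each corner of a non-root region, so the intersection graph is $B$.

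The manifold $M$ is the exterior of $L$ glued along a torus to (pair of pants)$\times S^1$. So it is irreducible, its boundary is incompressible, and $\operatorname{vol}(M)=\operatorname{vol}(S^3\setminus L)$.

By Theorem D there is $p\in\mathcal P(B)$ with $0<\operatorname{vol}(S^3\setminus L)\le F(p)$. Since $F(p)>0$, some $p_{e_0}$ lies in $(0,1)$. By Theorem C,
$$\operatorname{vol}(S^3\setminus L)\le F(p)\le2\pi\log\tau(G)-2\pi H(p_{e_0})<2\pi\log\tau(G).\qquad∎$$

### Proof of Theorem B

Make the same construction in $T^2\times I$, with an $\alpha$-curve for every region. It presents the exterior of $L$, and its intersection graph is the connected graph $B$.

*The graph $B$ is elementary.* Let $e=zz'$ be an edge of a Tait graph $G$. We find a path that starts at $z$ along $e$ and whose first self-intersection closes a noncontractible cycle. If $e$ is a loop, it is such a path. If the component of $G-z$ containing $z'$ has a noncontractible cycle, walk to that cycle and around it. Otherwise the component lifts to a finite subgraph of the plane. Since there is no cut vertex, that lift is adjacent to two different lifts of $z$. This gives a noncontractible cycle through $e$.

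Extend the path by trees directed towards it, obtaining a connected spanning subgraph in which every vertex has out-degree one. Its complement in the torus is an annulus. So the remaining edges form a connected spanning subgraph of $G^*$ with exactly one cycle, which can also be directed with out-degree one. This gives a perfect matching that pairs $z$ with $e$.

Thus $B$ is elementary. Crossings have degree four, so $\operatorname{pm}(B)\ge4$. By Theorem D, it remains to prove $F(p)\le2\pi\,\mathrm m(P_B)$ for every $p\in\mathcal P(B)$.

*The entropy bound.* Cut an $n\times n$ square of fundamental domains out of the lift of $B$, with boundary avoiding the vertices. Double it across its boundary, reversing black and white in the second copy. This gives a planar bipartite graph $B_n$. The weights $p$ induce a point of $\mathcal P(B_n)$, so Theorem C gives
$$\log\operatorname{pm}(B_n)\ge n^2F(p)/\pi-O(n).\tag{12}$$

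A matching can use the edges crossing the boundary in at most $2^{O(n)}$ ways. Fix one. The vertices it covers are not enclosed by any cycle within either half. So by Kasteleyn's theorem, the number of completions in each half is the absolute determinant of a signed adjacency matrix with the periodic Kasteleyn signs.

After padding by an identity block, this matrix has bounded norm and differs by rank $O(n)$ from the Kasteleyn matrix $\mathsf K_n$ of the $n\times n$ torus. Let $s_j$ denote singular values. By interlacing, for every $\delta>0$,
$$\log\operatorname{pm}(B_n)\le2\sum_j\log(s_j(\mathsf K_n)+\delta)+O_\delta(n).$$
The Fourier transform splits $\mathsf K_n$ into the matrices $\mathsf K(z,w)$ with $z^n=w^n=1$, and by definition $P_B=\det\mathsf K(z,w)$. Combine this with (12), divide by $2n^2$, and let $n\to\infty$:
$$\frac{F(p)}{2\pi}\le\int_{|z|=|w|=1}\sum_j\log\big(s_j(\mathsf K(z,w))+\delta\big),$$
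where the integral is against Haar probability measure. As $\delta\downarrow0$, the right side decreases to $\mathrm m(P_B)$. ∎
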